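# The reverse Brunn–Minkowski inequality for arbitrary compact sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A\subset\mathbb R^n$ be a compact set of positive measure with $|A+tA|\le K^n|A|$ for $0\le t\le1$. We show that $A$ has a Milman ellipsoid, and satisfies the reverse Brunn–Minkowski inequality, with constant $K^{C}$, where $C$ is absolute. The hypothesis is also necessary, up to a polynomial change of $K$. For $p$-convex bodies we obtain the constant $C^{1/p}$. This improves Litvak's bound $(2/p)^{C/p}$ and matches his lower bound $c^{1/p}$.

## 1. Introduction

### Previous results

Milman [M] proved that for symmetric convex bodies $A_1,A_2\subset\mathbb R^n$ there is a volume-preserving linear map $u$ with

$$|uA_1+A_2|^{1/n}\le C\big(|A_1|^{1/n}+|A_2|^{1/n}\big),\tag{1}$$

where $C$ is absolute. Bastero, Bernués and Peña [BBP] extended (1), with a constant $C(p)$, to unit balls of $p$-norms ($p$-balls), $0<p\le1$. More generally they treated bodies with $p(A)\ge p$. Here $p(A)$ is the supremum of those $q$ for which a volume-preserving affine image of $A$ lies in a $q$-ball of volume at most $8^{n/q}|A|$. They remarked that some condition on the sets is necessary.

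Litvak [L] proved that the best constant for $p$-balls satisfies

$$c^{1/p}\le C(p)\le C^{\ln(2/p)/p}\tag{2}$$

with absolute constants $c,C>1$. To my knowledge these are the best previous bounds, and no description of the sets satisfying (1) was known.

Related work includes covering estimates for quasi-convex bodies [LMP] and a version of (1) for convex measures [BM]. For general random vectors, El Fartass, Gavalakis and Kontoyiannis [EGK] recently bounded the Ruzsa distance to a Gaussian by a multiple of the entropic doubling, provided the doubling is within a dimension-dependent $\varepsilon_0$ of its minimum. They also showed that small doubling alone does not suffice.

### New results

For a compact set $A\subset\mathbb R^n$ with $|A|>0$ put

$$K(A)=\sup_{0\le t\le1}\left(\frac{|A+tA|}{|A|}\right)^{1/n}.$$

This is an affine invariant, and $K(A)\ge2$ by the Brunn–Minkowski inequality. If $A$ is star-shaped, then $K(A)^n$ is just the doubling constant $|A+A|/|A|$. Let $N(A,E)$ be the least number of translates of $E$ that cover $A$.

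**Theorem 1.** *There is an absolute constant $C$ such that the following hold for all $n$ and all compact sets $A,A_1,A_2\subset\mathbb R^n$ of positive measure.*

*(a) There is an ellipsoid $E$ with $|E|=|A|$ and $N(A,E)\le K(A)^{Cn}$ such that, for every compact $L$,*
$$K(A)^{-C}|E+L|^{1/n}\le|A+L|^{1/n}\le K(A)^{C}|E+L|^{1/n}.$$

*(b) There is $u\in SL_n(\mathbb R)$ such that, for all $s_1,s_2>0$,*
$$|s_1uA_1+s_2A_2|^{1/n}\le\big(K(A_1)K(A_2)\big)^{C}\big(s_1|A_1|^{1/n}+s_2|A_2|^{1/n}\big).$$

*(c) Conversely, if $|A+E|^{1/n}\le\mu\,(|A|^{1/n}+|E|^{1/n})$ for some ellipsoid $E$ with $|E|=|A|$, then $K(A)\le16\mu^2$.*

Thus a class of such sets that contains the Euclidean balls satisfies (1) with a dimension-free constant **if and only if** $K$ is bounded on it.

**Corollary 2.** *The theorem of [BBP] holds with $C(p)\le C^{1/p}$, where $C$ is absolute. The same bound holds for non-symmetric $p$-convex bodies. By (2), it is optimal up to the value of $C$.*

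*Proof.* If $B$ is $p$-convex, then $B+tB\subset(1+t^p)^{1/p}B$, so $K(B)\le2^{1/p}$. It follows that $p(A)\ge p$ implies $K(A)\le16^{1/p}$. Apply Theorem 1(b). ∎

Two examples show the scope of the theorem.

* The dilates in the definition of $K$ are needed. The set $A=\{0,\dots,N-1\}+[0,1/N]\subset\mathbb R$ has $|A|=1$ and $|A+A|\le4$, but $|A+[0,1]|\ge N$.
* Theorem 1 reaches sets that [BBP] does not. For $n\ge3$ let $A$ be the union of the Euclidean unit ball and the segments $[-2^n,2^n]e_i$. Up to a null set, $A+A$ is covered by $n(2^{n+1}+1)$ balls of radius $2$, so $K(A)$ is bounded. But a $q$-ball containing a translate of $A$ contains the cube $2^n(2n)^{-1/q}[-1,1]^n$, so $p(A)\le\log_2(16n)/n$.

We deduce Theorem 1 from a statement about differential entropy $h$.

**Theorem 3.** *Let $X$ be a random vector in $\mathbb R^n$ with finite second moment and finite entropy, and let $X'$ be an independent copy. There is a nondegenerate Gaussian vector $G$, independent of $X$, such that*
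$$2h(X+G)-h(X)-h(G)\le C\sup_{|t|\le1}\big[h(X+tX')-h(X)\big],$$
*where $C$ is an absolute constant.*

### Method and credit

Call the supremum in Theorem 3 $\Delta$. The proof alternates two reductions. Section 3 reduces $\Delta$ to $O(n)$ at a cost $O(\Delta)$. Section 4 then reduces the dimension by a fixed proportion at a cost $O(n)$. Milman's theorem is not used. One step is a compactness argument, and I do not compute $C$.

The fibring inequality, the passage to sums and fibres, and the use of near-equality to obtain conditional independence come from the proof of Marton's conjecture by Gowers, Green, Manners and Tao [GGMT]; see also [Ra]. The tree of sums and fibres is Arıkan's polarization scheme [A]. Step 2 of Lemma 6 was suggested by submodularity arguments for almost invariant subspaces (for that problem see [KP]). Lemma 8 combines the projection identity for scores, due to Stam and Blachman, with Hermite expansions as used by Brown and Barron [B]. Its conclusion is in the spirit of Hochman's inverse theorem [H].

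## 2. Entropy preliminaries

An *ensemble* in a Euclidean space is a random vector $X$ together with a *label* $\omega$ (another random vector), such that $\mathbb E|X|^2<\infty$ and $h(X\mid\omega)>-\infty$. An ordinary random vector has a constant label. Independent copies of $X$ are independent copies of the pair $(X,\omega)$. A sum of ensembles carries all their labels.

**Convention.** Every entropy and mutual information is conditional on the labels of the ensembles occurring in it. For example, $h(X)$ means $h(X\mid\omega)$.

If $(Y,Z)$ is an ensemble in a product space, then $Y$ is an ensemble. So is $Z|Y$, the vector $Z$ with $Y$ appended to its label. Indeed, $h(Y)$ and $h(Z\mid Y)$ are less than $+\infty$ and have a finite sum. For the same reason, given linearly independent linear forms in independent ensembles, the entropy of one form conditional on the others is finite. This justifies the subtractions of entropies below.

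For independent $X,Y$ we have $h(X+Y)-h(X)=I(Y;X+Y)\ge0$. By data processing, this quantity does not increase when an independent summand is added to $X$. Put

$$k_t(X)=h(X+tX')-h(X),\qquad k(X)=k_1(X),\qquad\Delta(X)=\sup_{|t|\le1}k_t(X).$$

These are nonnegative, and finite by the second moment bound. For independent copies $X_i$ of an ensemble $X$ in $\mathbb R^n$, and reals $t_i$ not all zero, adding the summands one at a time gives

$$h\Big(\sum_{i=1}^Nt_iX_i\Big)\le h(X)+n\log\max_i|t_i|+(N-1)\Delta(X).\tag{3}$$

The quantity $k_t$ is invariant under linear isomorphisms and additive on independent pairs. It satisfies the *fibring inequality*

$$k_t(Y)+k_t(Z|Y)\le k_t\big((Y,Z)\big),\tag{4}$$

because $h(Y+tY',Z+tZ')\ge h(Y+tY')+h(Z+tZ'\mid Y,Y')$.

We shall also use

$$\Delta(X)\le3\sup_{1\le|s|\le2}k_s(X).\tag{5}$$

To prove it, write $t\in[-1,1]$ as $s+s'$ with $|s|,|s'|\in[1,2]$. Then

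$$\begin{aligned}k_t(X)&\le h(X_1+X_2+tX_3)-h(X)=k(X)+I(X_3;X_1+X_2+tX_3)\\&\le k(X)+I(X_3;X_1+sX_3,\,X_2+s'X_3)\le k(X)+k_s(X)+k_{s'}(X).\end{aligned}$$

Let $G_\Sigma$ denote a centred Gaussian vector with covariance $\Sigma$, independent of everything else. For $\Sigma>0$ define

$$\begin{aligned}a_X(\Sigma)&=h(X+G_\Sigma)-h(X)=I(G_\Sigma;X+G_\Sigma),\\ b_X(\Sigma)&=h(X+G_\Sigma)-h(G_\Sigma)=I(X;X+G_\Sigma),\end{aligned}$$

and put $M(X)=\inf_{\Sigma>0}\,[a_X(\Sigma)+b_X(\Sigma)]$. Our goal is $M\le C\Delta$. In dimension zero all these quantities are $0$.

Finally, let $X^+=X_1+X_2$ and $X^-=X_1|(X_1+X_2)$. For a word $w$ in the letters $+,-$, define $X^w$ recursively by $X^{\emptyset}=X$ and $X^{w\pm}=(X^w)^\pm$.

**Lemma 4.** *We have*
$$h(X^\pm)=h(X)\pm k(X),\qquad k(X^+)+k(X^-)\le2k(X),\qquad M(X)\le M(X^\pm)+k(X).$$

*Proof.* The first statement is the chain rule. The second is (4) applied to $(X_1+X_2,X_1)$. For the third, note that $h(X^++G_\Sigma)\ge h(X+G_\Sigma)$ and
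$$h(X^-+G_\Sigma)=h(X+G_\Sigma)-I(X_1+G_\Sigma;X_1+X_2)\ge h(X+G_\Sigma)-k(X).$$
Insert these and the first statement into $a_{X^\pm}+b_{X^\pm}=2h(X^\pm+G_\Sigma)-h(X^\pm)-h(G_\Sigma)$. ∎

## 3. Reducing Δ to a multiple of the dimension

**Proposition 5.** *There are absolute constants $\Lambda,C_1$ such that for every ensemble $X$ in $\mathbb R^n$ there is an ensemble $Y$ in $\mathbb R^n$ with*
$$\Delta(Y)\le\Lambda n,\qquad M(X)\le M(Y)+C_1\Delta(X).$$

The main point is that $k$ cannot stay constant along the tree of words if the entropy of a sum is insensitive to its coefficients.

**Lemma 6.** *There is no sequence of ensembles $Y$ (in any dimensions) and numbers $\delta>0$ along which both of the following hold.*

*(i) For each fixed word $w$, $\ k(Y^w)=(1+o(1))\delta$.*

*(ii) For each fixed tuple $c_1,\dots,c_q$ of positive integers, $\ h(\sum c_jY_j)\le h(\sum Y_j)+o(\delta)$, where the $Y_j$ are independent copies of $Y$.*

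*Proof.* Suppose there is such a sequence. For vectors in the space of $Y$, write $H(\cdot)=(h(\cdot)-h(Y))/\delta$, and similarly for conditional entropies. Let $s(w)$ be the number of plus signs in $w$ less the number of minus signs. By (i) and Lemma 4,

$$H(Y^w)=s(w)+o(1).\tag{6}$$

Adding independent summands increases entropy. So (ii) and (6) give, for fixed $d$ and fixed integers $c_j\ge0$ not all zero,

$$H\Big(\sum_{j=1}^{2^d}c_jY_j\Big)\le d+o(1).\tag{7}$$

Fix a large integer $\rho$ and put $r=2^\rho$.

*Step 1: two nearly independent vectors whose sum has little extra entropy.* Take independent copies $Y_x$ indexed by $x\in\{0,1\}^r$, and let
$$S=\sum_xY_x,\qquad S_i=\sum_{x:\,x_i=1}Y_x.$$
Let $\mathcal E_i$ be the collection of the $2^{r-1}$ sums $Y_x+Y_{x'}$ over the edges $\{x,x'\}$ of the cube in direction $i$. It determines $S$ and every $S_j$ with $j\ne i$.

The ensemble $S_i|S$ is a copy of $Y^{+\cdots+-}$, and $S_i|\mathcal E_i$ is a copy of $Y^{-+\cdots+}$. Both words have $r-1$ plus signs. By (6),

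$$H(S_i\mid S)=r-2+o(1),\qquad H(S_i\mid\mathcal E_i)=r-2+o(1).\tag{8}$$

For nonempty $\Gamma\subset\{1,\dots,r\}$ let $S_\Gamma=\sum_{i\in\Gamma}S_i$. By symmetry, $H(S_\Gamma\mid S)$ depends only on $\ell=|\Gamma|$; call it $\theta(\ell)$. For $i\in\Gamma$ we have $h(S_\Gamma\mid S)\ge h(S_\Gamma\mid\mathcal E_i)=h(S_i\mid\mathcal E_i)$. Together with (7) and (8) this gives

$$r-2-o(1)\le\theta(\ell)\le r+o(1).\tag{9}$$

Hence some $\ell\in\{1,2,4,\dots,r/2\}$ satisfies $\theta(2\ell)-\theta(\ell)\le2/\rho+o(1)$. Passing to a subsequence, we may take $\ell$ fixed. Choose disjoint $\Gamma,\Gamma'$ of size $\ell$, and put $U=S_\Gamma$, $V=S_{\Gamma'}$. By data processing, the chain rule and (8),
$$I(U;V\mid S)\le I\big((S_i)_{i\in\Gamma};(S_j)_{j\in\Gamma'}\mid S\big)\le\sum_{i\in\Gamma}\big[h(S_i\mid S)-h(S_i\mid\mathcal E_i)\big]=o(\delta).$$
Also $I(U;U+V\mid S)=h(U+V\mid S)-h(V\mid S)+I(U;V\mid S)$. Therefore

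$$I(U;V\mid S)+I(U;U+V\mid S)\le\big(2/\rho+o(1)\big)\delta.\tag{10}$$

*Step 2: an approximate supermartingale.* For an ensemble $Z$ independent of the $Y_x$, set $f(Z)=H(Z+U\mid S)$. By symmetry, $f(Z)=H(Z+V\mid S)$ as well. For independent copies $Z_1,Z_2$,

$$\begin{aligned}2h(Z+U\mid S)&\ge h(Z_1+U,\;Z_2+V\mid S)\\
&=h(Z_1+Z_2+U+V\mid S)+h(Z_1+U\mid Z_1+Z_2+U+V,\,S)\\
&\ge h(Z_1+Z_2+U\mid V,S)+h(Z_1+U\mid Z_1+Z_2,\,U+V,\,S)\\
&\ge h(Z^++U\mid S)-I(U;V\mid S)+h(Z^-+U\mid S)-I(U;U+V\mid S).\end{aligned}$$

By (10),

$$\tfrac12\big(f(Z^+)+f(Z^-)\big)\le f(Z)+1/\rho+o(1).\tag{11}$$

Now let $Z$ be the sum of $2^r$ fresh copies of $Y$. By (7), $f(Z)\le r+1+o(1)$. Let $w$ be a uniformly random word of length $\rho$. Iterating (11) gives
$$\mathbb E_wf(Z^w)\le r+2+o(1).$$
On the other hand, (6) and (9) give
$$f(Z^w)\ge\max\{H(Z^w),\,H(U\mid S)\}\ge r+\max\{s(w),-2\}-o(1).$$
Thus $\mathbb E_w\max\{s(w),-2\}\le2$. But $s(w)$ is a sum of $\rho$ independent signs, and the left side is at least $\frac12\mathbb E|s(w)|-2$, which tends to infinity with $\rho$. For large $\rho$ this is a contradiction. ∎

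**Proof of Proposition 5.** We obtain hypothesis (ii) by a random dilation. Suppose $\Delta=\Delta(X)\ge n$, and put $J=\sqrt{\Delta/n}$, so that $nJ\le\Delta$. Let $T$ be independent of $X$, with $\log|T|$ uniform on $[0,J]$ and with an independent uniform sign. Let $\tilde X$ be $TX$, with $T$ appended to the label.

By scaling, $(a_{\tilde X}+b_{\tilde X})(\Sigma)=\mathbb E\,(a_X+b_X)(\Sigma/T^2)$, so $M(X)\le M(\tilde X)$. By (3), $k(\tilde X)\le nJ+\Delta\le2\Delta$. Lemma 4 then gives, for a word $w$ of length $|w|$,

$$k(\tilde X^w)\le2^{|w|+1}\Delta,\qquad M(X)\le M(\tilde X^w)+2^{|w|+1}\Delta.\tag{12}$$

*Claim 1. For independent copies $Y_1,\dots,Y_q$ of $\tilde X^w$ and nonzero reals $c_j$,*

$$h\Big(\sum c_jY_j\Big)=h\Big(\sum Y_j\Big)+O(\Delta/J).\tag{13}$$

*The implied constant depends only on $w$, $q$ and an upper bound for $\max_j\big|\log|c_j|\big|$.*

Put $N=q2^{|w|}$. For $\tau\in(\mathbb R\setminus\{0\})^N$ write $\tau\mathbf X=(\tau_1X_1,\dots,\tau_NX_N)$, where the $X_i$ are independent copies of $X$. By induction on $w$, each $Y_j$ is a linear form in its own block of $2^{|w|}$ copies of $\tilde X$, conditioned on further forms in that block, and these forms together are linearly independent. So there are linearly independent forms $L_1,\dots,L_m,L$ in $N$ variables, depending only on $w$ and $q$, such that with
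$$\Phi(\tau)=h\big(L(\tau\mathbf X)\mid L_1(\tau\mathbf X),\dots,L_m(\tau\mathbf X)\big)$$
we have
$$h\Big(\sum Y_j\Big)=\mathbb E\,\Phi(\mathbf T),\qquad h\Big(\sum c_jY_j\Big)=\mathbb E\,\Phi(\mathbf T^c).$$
Here $\mathbf T$ consists of $N$ independent copies of $T$, and $\mathbf T^c$ is obtained by multiplying its $j$th block by $c_j$. The second identity holds because each $L_i$ involves a single block, so rescaling the blocks does not change the conditioning.

Complete $L_1,\dots,L_m,L$ to a basis of linear forms, and suppose $\big|\log|\tau_i|\big|\le J+O(1)$ for all $i$. By the chain rule, $\Phi(\tau)$ is one of $N$ conditional entropies whose sum is $Nh(X)+O(nJ)$. By (3), each of them is at most $h(X)+O(\Delta)$. Hence $|\Phi(\tau)-h(X)|=O(\Delta)$. The total variation distance between the laws of $\mathbf T$ and $\mathbf T^c$ is $O(1/J)$. This proves Claim 1.

*Claim 2. There is an absolute integer $\Lambda\ge1$ such that, whenever $\Delta>\Lambda n$, some word with $|w|\le\Lambda$ satisfies $\Delta(\tilde X^w)\le\Delta/2$.*

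Suppose not, and take a counterexample for each $\Lambda=1,2,\dots$. Along this sequence $J\to\infty$. By (12) we may pass to a subsequence along which
$$\kappa(w)=\lim k(\tilde X^w)/\Delta$$
exists for every word $w$. By (5) and (13), $\Delta(\tilde X^w)\le3k(\tilde X^w)+o(\Delta)$ for fixed $w$. Hence $\kappa_*:=\inf_w\kappa(w)\ge1/6$.

By Lemma 4, the nonnegative excess $e(w)=\kappa(w)-\kappa_*$ satisfies $e(w+)+e(w-)\le2e(w)$. For each $j$ choose a word $w_j$ with $e(w_j)\le4^{-j}$. Then $e(w_jw)\le2^{-j}$ whenever $|w|\le j$. Now choose a term of the sequence so far out that $Y=\tilde X^{w_j}$ satisfies:

* $|k(Y^w)/\Delta-\kappa_*|\le2^{1-j}$ for all $|w|\le j$;
* the error in (13) for copies of $Y$ is at most $2^{-j}\Delta$ for all $q\le j$ and $c_1,\dots,c_q\in\{1,\dots,j\}$.

As $j\to\infty$, these ensembles $Y$ with $\delta=\kappa_*\Delta$ contradict Lemma 6. This proves Claim 2.

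By Claim 2 and (12), as long as $\Delta>\Lambda n$ we can pass to a new ensemble for which $\Delta$ is at least halved, while $M$ decreases by at most $2^{\Lambda+1}\Delta$. Iterating proves the proposition with $C_1=2^{\Lambda+2}$. ∎

## 4. Reducing the dimension

**Proposition 7.** *Let $X$ be an ensemble in $\mathbb R^n$, $n\ge1$, with $\Delta(X)\le\Lambda n$. Put $\varepsilon=e^{-2\Lambda-6}$. There is an ensemble $Z$ in a space of dimension at most $(1-\varepsilon)n$ with*
$$\Delta(Z)\le(\Lambda+1)n,\qquad M(X)\le M(Z)+4\Lambda n/\varepsilon.$$

Symmetric matrices are ordered as quadratic forms, and we write $P[y]=\langle Py,y\rangle$. Let $G$ be a standard Gaussian vector independent of $(X,\omega)$. For $\Sigma>0$ put
$$F_X(\Sigma)=h(X+\Sigma^{1/2}G),\qquad P_X(\Sigma)=\operatorname{Cov}\big(\mathbb E[G\mid X+\Sigma^{1/2}G,\,\omega]\big).$$
Then $0\le P_X\le\mathrm{Id}$. The Fisher information matrix of $X+\Sigma^{1/2}G$ is $\Sigma^{-1/2}P_X\Sigma^{-1/2}$, and the mean square error matrix for estimating $X$ from it is $\Sigma^{1/2}(\mathrm{Id}-P_X)\Sigma^{1/2}$.

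We use three standard facts; see [PV], [Ri], and also [EGK] for the first limit in (F3).

* **(F1)** (De Bruijn's identity.) $F_X$ is continuous on the positive definite cone, and for $H\ge0$,
$$\frac{d}{ds}F_X(\Sigma+sH)\Big|_{s=0}=\tfrac12\operatorname{tr}\big(\Sigma^{-1/2}H\Sigma^{-1/2}P_X(\Sigma)\big).$$
* **(F2)** Adding independent noise decreases the Fisher information matrix and increases the mean square error matrix. Thus $P_X(s\Sigma)/s$ is nonincreasing in $s>0$, and $s\,(\mathrm{Id}-P_X(s\Sigma))$ is nondecreasing.
* **(F3)** $a_X(s\,\mathrm{Id})\to0$ as $s\to0$, and $b_X(s\,\mathrm{Id})\to0$ as $s\to\infty$.

These are usually stated without labels. They pass to ensembles by averaging over $\omega$ and dominated convergence, using $0\le P_X\le\mathrm{Id}$ for (F1) and monotonicity in $s$ for (F3).

The next inequality says that $P_X$ is close to a projection unless convolution reduces it.

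**Lemma 8.** *Let $P=P_X(\Sigma)$, $Q=P_{X+X'}(\Sigma)$ and $R=P_{(X+X')/\sqrt2}(\Sigma)$. Then*
$$P-P^2\le2(P-Q)+2(P-R).$$

*Proof.* Replacing $X$ by $\Sigma^{-1/2}X$, we may assume $\Sigma=\mathrm{Id}$. Fix $y\in\mathbb R^n$. Let $\xi=(X,\omega)$, $\xi'=(X',\omega')$ and standard Gaussians $G,G'$ be independent. Define the mean-zero random variables
$$\begin{aligned}u(\xi,G)&=\mathbb E[\langle y,G\rangle\mid X+G,\,\omega],\\ v&=\mathbb E[\langle y,G\rangle\mid X+X'+G,\,\omega,\omega'],\\ z&=\mathbb E[\langle y,G+G'\rangle\mid X+X'+G+G',\,\omega,\omega'].\end{aligned}$$
Their squared $L^2$ norms are $P[y]$, $Q[y]$ and $2R[y]$.

Let $g(G)=\mathbb E[u(\xi,G)\mid G]$, and let $g=\sum_{j\ge1}g_j$ be its Hermite expansion, with $g_j$ of degree $j$. Since $\mathbb E[u(\xi,G)\,G]=Py$, we have

$$\|g_1\|^2=P^2[y].\tag{14}$$

By the tower property, $v$ is a conditional expectation of $u(\xi,G)$, and also of $u(\xi',G)$. So each of these has squared distance $(P-Q)[y]$ from $v$. By the triangle inequality,

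$$P[y]-\|g\|^2=\tfrac12\|u(\xi,G)-u(\xi',G)\|^2\le2(P-Q)[y].\tag{15}$$

Similarly $z$ is a conditional expectation of $u(\xi,G)+u(\xi',G')$, so
$$\|u(\xi,G)+u(\xi',G')-z\|^2=2(P-R)[y].$$
Take the conditional expectation given $(G,G')$. This turns $z$ into a function of $\bar G=(G+G')/\sqrt2$. Hence the squared distance from $g(G)+g(G')$ to the space of functions of $\bar G$ is at most $2(P-R)[y]$. Mehler's formula gives $\mathbb E[g_j(G)\mid\bar G]=2^{-j/2}g_j(\bar G)$, so that squared distance equals $\sum_{j\ge1}(2-4\cdot2^{-j})\|g_j\|^2$. Therefore

$$\sum_{j\ge2}\|g_j\|^2\le2(P-R)[y].\tag{16}$$

Adding (15) and (16) and using (14) proves the lemma. ∎

From now on we drop the subscript $X$. Define
$$\Psi=2F_{X+X'}+2F_{(X+X')/\sqrt2}-4F.$$
By (F1) and Lemma 8, for $v\in\mathbb R^n$,

$$\frac d{ds}\Psi(\Sigma+svv^{T})\Big|_{s=0}\le-\tfrac12\big(P(\Sigma)-P(\Sigma)^2\big)[\Sigma^{-1/2}v]\le0.\tag{17}$$

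So $\Psi$ is nonincreasing in the matrix order. Computing its limits along $s\,\mathrm{Id}$ by (F3), we get

$$0\le\Psi\le4k(X)-n\log2.\tag{18}$$

This holds for every ensemble. In particular $\Delta(X)\ge(n\log2)/4$ always.

The dilates enter through the following approximate monotonicity.

**Lemma 9.** *If $0<\Sigma\le\Sigma'$ and $\lambda\ge1$, then*
$$F(\lambda\Sigma)-F(\Sigma)\le F(\lambda\Sigma')-F(\Sigma')+\Delta(X).$$

*Proof.* Put $t=\lambda^{-1/2}$ and $W=X+tX'+G_\Sigma$. Since $h(tX'+G_\Sigma)=F(\lambda\Sigma)+n\log t$, we have
$$F(\lambda\Sigma)-F(\Sigma)=I(X';W)-I(X;W)-n\log t.$$
By data processing, $I(X';W)$ lies in $[0,\Delta(X)]$ and $I(X;W)$ is nonincreasing in $\Sigma$. ∎

**Proof of Proposition 7.**

*Step 1: choosing two covariances.* For small $\sigma,\eta>0$, consider on the compact set $\{\sigma\,\mathrm{Id}\le\Sigma_1\le\Sigma_2\le\sigma^{-1}\mathrm{Id}\}$ the continuous function
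$$\Xi(\Sigma_1,\Sigma_2)=a(\Sigma_1)+b(\Sigma_2)+\frac{\Psi(\Sigma_1)-\Psi(\Sigma_2)}{\varepsilon}+\frac\eta2\log\frac{\det\Sigma_2}{\det\Sigma_1}.$$
All four terms are nonnegative. By (F3) and (18) we can choose $\sigma$, and then $\eta$, so that $\Xi(\sigma\,\mathrm{Id},\sigma^{-1}\mathrm{Id})\le4\Lambda n/\varepsilon$. Let $(\Sigma_1,\Sigma_2)$ be a minimizer. Then

$$a(\Sigma_1)+b(\Sigma_2)\le4\Lambda n/\varepsilon.\tag{19}$$

Let $\mathcal V$ be the range of $\Sigma_2-\Sigma_1$, let $m=\dim\mathcal V$, and write $P_i=P(\Sigma_i)$.

For $0\ne v\in\mathcal V$ and small $s>0$, the pairs $(\Sigma_1+svv^T,\Sigma_2)$ and $(\Sigma_1,\Sigma_2-svv^T)$ are admissible. The derivatives of $\Xi$ at $s=0$ along these paths are therefore nonnegative. Put $y_i=\Sigma_i^{-1/2}v$. By (F1) and (17),
$$\Big(P_1-\frac{P_1-P_1^2}{\varepsilon}\Big)[y_1]\ge\eta|y_1|^2>0,\qquad\Big(\mathrm{Id}-P_2-\frac{P_2-P_2^2}{\varepsilon}\Big)[y_2]\ge\eta|y_2|^2>0.$$
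Each of these two forms is positive definite on an $m$-dimensional subspace, so each has at least $m$ positive eigenvalues. Hence $P_1$ has at least $m$ eigenvalues greater than $1-\varepsilon$, and $P_2$ has at least $m$ eigenvalues less than $\varepsilon$.

*Step 2: $m\le(1-\varepsilon)n$.* Otherwise $\operatorname{tr}(\mathrm{Id}-P_1)\le2\varepsilon n$ and $\operatorname{tr}P_2\le2\varepsilon n$. By (F1), $\frac d{ds}F(s\Sigma)=\operatorname{tr}P(s\Sigma)/(2s)$. So (F2) gives
$$F(\Sigma_1)-F(\varepsilon\Sigma_1)\ge\int_\varepsilon^1\Big(\frac n{2s}-\frac{\varepsilon n}{s^2}\Big)ds\ge\frac n2\log\frac1\varepsilon-n=(\Lambda+2)n$$
and
$$F(\Sigma_2/\varepsilon)-F(\Sigma_2)\le\int_1^{1/\varepsilon}\varepsilon n\,ds\le n.$$
Lemma 9 with $\Sigma=\varepsilon\Sigma_1$, $\Sigma'=\Sigma_2$ and $\lambda=1/\varepsilon$ now yields $(\Lambda+2)n\le n+\Lambda n$, a contradiction.

*Step 3: the ensemble $Z$.* If $m=0$, then $\Sigma_1=\Sigma_2$ and (19) finishes the proof. Otherwise take independent centred Gaussians $G_1$ and $G_2$ with covariances $\Sigma_1$ and $\Sigma_2-\Sigma_1$. Then $G_2$ is nondegenerate in $\mathcal V$. Put
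$$Y=X+G_1,\qquad W=Y+G_2,\qquad Z=G_2|W.$$
The triple $(W,G_2,X)$ is the image of $(X,G_1,G_2)$ under a linear isomorphism. So $Z$ is an ensemble in $\mathcal V$, and two applications of (4) give, for $|t|\le1$,
$$k_t(Z)\le k_t(X)+\frac{n+m}2\log(1+t^2)\le(\Lambda+1)n.$$

Let $G'$ be any nondegenerate centred Gaussian in $\mathcal V$, independent of everything else, and let $\Sigma'$ be its covariance. The vector $G_1-G'$ has covariance $\Sigma_1+\Sigma'$, and
$$X+G_1-G'=Y-G'=W-(G_2+G').$$
Since $G'$ is independent of $W$,
$$a(\Sigma_1+\Sigma')-a(\Sigma_1)=I(G';Y-G')\le I(G';G_2+G'\mid W)=a_Z(\Sigma').$$
By the chain rule and data processing,
$$\begin{aligned}b(\Sigma_1+\Sigma')=I(X;Y-G')&\le I(X;W)+I(X;G_2+G'\mid W)\\&\le b(\Sigma_2)+I(G_2;G_2+G'\mid W)=b(\Sigma_2)+b_Z(\Sigma').\end{aligned}$$
Add these two inequalities, use (19), and take the infimum over $\Sigma'$. ∎

## 5. Proofs of the theorems

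**Proof of Theorem 3.** Take $\Lambda,C_1$ from Proposition 5 and $\varepsilon$ from Proposition 7. Put
$$C_2=\varepsilon^{-1}\big(4\Lambda/\varepsilon+C_1(\Lambda+1)\big).$$
We show by induction on $n$ that $M(X)\le C_1\Delta(X)+C_2n$ for every ensemble in dimension $n$. This is trivial for $n=0$.

For $n\ge1$, apply Proposition 5 to $X$, then Proposition 7 to the resulting $Y$, and then the induction hypothesis to the resulting $Z$. This gives
$$M(X)\le C_1\Delta(X)+\frac{4\Lambda n}\varepsilon+C_1(\Lambda+1)n+C_2(1-\varepsilon)n=C_1\Delta(X)+C_2n.$$
By (18), $n\le4\Delta(X)/\log2$. So for $n\ge1$ we have $M(X)<C\Delta(X)$ with an absolute $C$. This is the theorem. ∎

For Theorem 1 we need the measure versions of two lemmas of Ruzsa. For nonempty compact sets $A,B,L$,

$$|A|\,|L-B|\le|L+A|\,|A+B|,\qquad N(A,B-B)\le\frac{|A+B|}{|B|}\quad\text{if }|B|>0.\tag{20}$$

The first follows by integrating the convolution $1_{L+A}*1_{-(A+B)}$, which is at least $|A|$ on $L-B$. The second follows by taking a maximal family of disjoint translates $x+B$ with $x\in A$.

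**Proof of Theorem 1.** (a) Write $K=K(A)$, and let $X$ be uniform on $A$. For $0\le t\le1$, (20) gives
$$|A-tA|\le\frac{|A+A|\,|A+tA|}{|A|}\le K^{2n}|A|.$$
Entropy is at most the logarithm of the volume of the support, so $\Delta(X)\le2n\log K$.

By Theorem 3 there is $\Sigma$ with $a_X(\Sigma),b_X(\Sigma)\le\beta:=C_3n\log K$, where $C_3$ is absolute. Since $K\ge2$, we may assume $\beta\ge n$. After a linear change of variables, $\Sigma=\mathrm{Id}$. Let $\gamma$ be the standard Gaussian measure, and put $v=(2\pi)^{n/2}$.

The density of $X+G$ at $x$ is $\gamma(A-x)/|A|$. Its maximum is at least $e^{-h(X+G)}\ge e^{-\beta}/|A|$. After translating $A$, we therefore have $\gamma(A)\ge e^{-\beta}$.

Let $B$ be the centred Euclidean ball of radius $\sqrt{12\beta}$. Since $\mathbb Ee^{|G|^2/4}=2^{n/2}$, we have $\gamma(\mathbb R^n\setminus B)\le2^{n/2}e^{-3\beta}\le\frac12e^{-\beta}$. So $A_0=A\cap B$ satisfies
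$$|A_0|\ge v\,\gamma(A_0)\ge ve^{-2\beta}.$$
In the other direction, $\gamma(B)\le1$ gives $|B|\le ve^{6\beta}$, and
$$|A|=e^{h(X)}\le e^{h(X+G)}\le e^{h(G)+\beta}\le ve^{2\beta}.$$
Thus $|A_0|$, $|A|$ and $|B|$ are within a factor $e^{8\beta}$ of each other. As $A_0-A_0\subset2B$, (20) gives
$$N(A,2B)\le\frac{|A+A_0|}{|A_0|}\le K^ne^{8\beta}.$$

Let $E$ be the centred ball of volume $|A|$. Then $2B=rE$ with $r\le2e^{8\beta/n}$, so $N(2B,E)\le(1+2r)^n\le5^ne^{8\beta}$. Hence
$$N:=N(A,E)\le(5K)^ne^{16\beta}\le K^{C_4n}$$
with $C_4$ absolute.

For compact $L$ we get $|A+L|\le N|E+L|$. In particular $|A+E|\le2^nN|A|$. By (20) and $E=-E$,
$$|E+L|\le\frac{|A+E|}{|A|}\,|A+L|\le2^nN\,|A+L|.$$
This proves (a) with $C=C_4+1$.

(b) Let $E_1,E_2$ be the centred ellipsoids given by (a). Choose $u\in SL_n(\mathbb R)$ so that $uE_1$ is a dilate of $E_2$. The set $s_1uA_1+s_2A_2$ is covered by $N(A_1,E_1)N(A_2,E_2)$ translates of $s_1uE_1+s_2E_2$, and
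$$|s_1uE_1+s_2E_2|^{1/n}=s_1|A_1|^{1/n}+s_2|A_2|^{1/n}.$$
The covering bounds in (a) finish the proof.

(c) We may assume that $E$ is centred. By (20), $N(A,2E)\le(2\mu)^n$. For $0\le t\le1$ the set $A+tA$ is then covered by at most $(2\mu)^{2n}$ translates of $4E$. Hence $|A+tA|\le(16\mu^2)^n|A|$. ∎
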